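\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\1}{{\bf 1}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\bbE}{{\mathbb E}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\LIM}{LIM}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The covariogram problem in all dimensions]{Two-point dilation volumes of convex bodies: the covariogram problem in all dimensions}
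\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The volumes of the dilations of a convex body in $\R^n$ by all two-point sets carry the same information as its covariogram. We determine exactly what this information says about the body, in every dimension and without regularity assumptions: two convex bodies have the same covariogram if and only if, up to a translation, one arises from the other by reflecting a direct summand. Hence every directly indecomposable convex body, in particular every smooth and every strictly convex one, is determined by its covariogram up to translation and point reflection. The result is applied to contact distributions of Boolean models. The proof turns a factorization of the Fourier--Laplace transform into a Minkowski decomposition of the body. A direct decomposition is then obtained from the Fourier energy carried by a part of the boundary of codimension two.
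\end{abstract}

\keywords{Boolean model; convex body; covariogram; dilation volume; direct summand; phase retrieval; surface area measure}
\subjclass[2020]{52A20, 52A22, 42B10, 32A15, 60D05}

\maketitle

\section{Introduction}

Let $K\subset\R^n$ be a convex body with surface area measure $S_K$, and let $Q$ be a compact structuring element with support function $h_Q$. The dilation volume $\lambda_n(K+rQ)$ has the right derivative $\int h_Q\,dS_K$ at $r=0$. Kiderlen and Rataj \cite{KR} proved this formula for all sets of finite volume and finite perimeter when $Q$ is finite. Part of their motivation is an inverse problem. The derivatives for three-point sets $Q$ determine $S_K$, and hence a convex body up to translation. For two-point sets the situation is different. We have
\[
\lambda_n(K+\{0,y\})=2\lambda_n(K)-g_K(y),\qquad g_K(y)=\lambda_n(K\cap(K+y)),
\]
where $g_K$ is the \emph{covariogram} of $K$. Matheron's formula
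\begin{equation}\label{eq:matheron}
\lim_{r\to0+}\frac{g_K(0)-g_K(ry)}{r}=\frac12\int_{S^{n-1}}|y\cdot u|\,S_K(du)
\end{equation}
(see \cite{Gal} for sets of finite perimeter) yields only the even part of $S_K$.

It is natural to ask how much more is learned from the two-point dilation volumes at all scales. This is the \emph{covariogram problem}, posed by Matheron \cite{Mat} in 1986: does $g_K$ determine $K$ among all convex bodies, up to translation and reflection in a point? Equivalently, one wants to recover $K$ from its chord length distributions in all directions, or from the modulus of the Fourier transform of $\1_K$; see the survey \cite{Bsurvey}.

Averkov and Bianchi \cite{AB} gave a positive answer in the plane, following the partial results in \cite{Nagel,BSV,B05}. In $\R^3$, Bianchi \cite{B09} settled the case of polytopes, and Liu, Lu, Sun and Yang \cite{LLSY} have very recently settled the general case. For $n\geq4$ there are counterexamples, due to Bianchi \cite{B05}. Write $K=K_1\oplus K_2$, and call $K_1,K_2$ \emph{direct summands}, if $K=K_1+K_2$ with compact convex sets $K_1,K_2$ lying in complementary linear subspaces. The covariogram of such a body is a product, so it is also the covariogram of $(-K_1)\oplus K_2$. The body $K$ is \emph{directly indecomposable} if in every such representation one summand is $\{0\}$.

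Bianchi \cite{B09} pointed out, in the context of polytopes, that for $n\geq4$ the problem should be posed for directly indecomposable bodies. The positive results in these dimensions concern special classes: centrally symmetric bodies, simplicial polytopes in general position and Baire-typical bodies (see \cite{GSW,Bsurvey}), and determination within the class of positively curved bodies of class $C^{r(n)}$, where $r(n)\geq8$ grows with $n$ \cite{B16}. To our knowledge even the case of positively curved $C^2$ bodies was open.

Our main result says that there are no counterexamples other than Bianchi's.

\begin{theorem}\label{thm:main}
Let $K,H\subset\R^n$ be convex bodies. Then $g_K=g_H$ if and only if there is a direct decomposition $K=K_1\oplus K_2$, possibly with one summand equal to $\{0\}$, such that $H$ is a translate of $(-K_1)\oplus K_2$.
\end{theorem}

Every convex body is a direct sum of directly indecomposable summands of positive dimension, uniquely up to their order \cite[Section~3.2]{Sch}. So the theorem has the following immediate consequence.

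\begin{corollary}\label{cor:main}
Suppose that exactly $m$ of the directly indecomposable summands of a convex body $K$ are not centrally symmetric. Then there are exactly $2^m$ translation classes of convex bodies with covariogram $g_K$. Thus $g_K$ determines $K$ among convex bodies, up to translation and reflection, if and only if $m\leq1$. This holds in particular if $K$ is strictly convex or has $C^1$ boundary.
\end{corollary}

The corollary identifies the bodies that satisfy the uniqueness hypothesis of the reconstruction algorithms in \cite{BGK}. It also has a consequence for random sets. The contact distribution function of a stationary random closed set $Z$ is $H_Q(r)=\Pr(Z\cap rQ\neq\emptyset\mid 0\notin Z)$.

\begin{theorem}\label{thm:boolean}
Consider two stationary Boolean models in $\R^n$ with positive intensities and deterministic convex bodies $K$ and $H$ as grains. Their contact distribution functions agree for all $Q=\{0,y\}$, $y\in\R^n$, if and only if the intensities are equal and $K,H$ are related as in Theorem~\ref{thm:main}.
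\end{theorem}

The proof starts from a standard principle of phase retrieval (see \cite{B16}): the Laplace transforms of $\1_K$ and $\1_H$ can be written as $A(z)B(z)$ and $A(-z)B(z)$ with entire functions $A,B$. From \cite{LLSY} we take the important idea of shifting the two factors in opposite directions, and the vector field on $K$ that this produces. Lemmas~\ref{lem:fact} and~\ref{lem:shift} below are essentially theirs; we include short proofs. They study this vector field in a boundary layer in order to compare the odd parts of $S_K$ and $S_H$ in $\R^3$, and Corollary~\ref{cor:S} is an $n$-dimensional form of that comparison. We also use scaling limits of plurisubharmonic functions, as in \cite{HS}, and the local geometry of exponential families, as in \cite{BE}.

The new difficulty in higher dimensions is that both factors may really matter, so that a direct sum has to be found. We first show that $K=M+N$ and $H=-M+N$ for convex sets $M,N$ attached to $A,B$. If $H$ is not a translate of $\pm K$, both sets turn out to be lower dimensional. Their sum need not be direct, so we study the sections of $K$ parallel to $M$. A comparison of opposite faces shows that these sections are intersections of slabs that move linearly and keep their widths. An identity for the sections lying in the boundary of $K$, combined with Pr\'ekopa's theorem, then shows that all sections have the same volume. Hence they are translates of each other.

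Section~\ref{sec:prelim} contains notation and three general lemmas. The sets $M$ and $N$ are constructed in Section~\ref{sec:MN}. Opposite faces are compared in Section~\ref{sec:faces}, and the identity for boundary sections is proved in Section~\ref{sec:corner}. Theorem~\ref{thm:main} follows in Section~\ref{sec:proof}, and Theorem~\ref{thm:boolean} in Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

Our reference for convex geometry is \cite{Sch}. A convex body is a compact convex set with interior points. For a nonempty compact convex set $Q$ we write $w_Q(u)=h_Q(u)+h_Q(-u)$ for the width function and $Q^u$ for the face with outer normal $u$. Recall that $h_{Q^u}(\theta)$ is the directional derivative of $h_Q$ at $u$ in direction $\theta$. If $Q$ is a convex body in some subspace, then $\sigma_Q$ is the surface measure on its boundary in that subspace, $\nu_Q$ is the outer unit normal, and $S_Q$ is the image of $\sigma_Q$ under $\nu_Q$. Both measures depend weakly continuously on $Q$.

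The letters $c,C$ denote positive constants. They may depend on the bodies and on fixed test functions, but not on variable points or on parameters that are sent to a limit, unless a subscript says so. We write $f\asymp g$ if $cg\leq f\leq Cg$. For a convex body $K\subset\R^n$ put
\[
F_K(z)=\int_K e^{z\cdot p}\,dp,\qquad z\in\C^n,
\]
and let $F^-(z)=F(-z)$ for any function $F$. Then $g_K=g_H$ is equivalent to $F_KF_K^-=F_HF_H^-$. It implies $\lambda_n(K)=\lambda_n(H)$ and $w_K=w_H$.

The first lemma is a weighted Fourier version of \eqref{eq:matheron}.

\begin{lemma}\label{lem:energy}
If $\theta\in\R^n$ and $\psi$ is even and continuous on $S^{n-1}$, then
\[
\lim_{R\to\infty}R\int_{\R^n}\frac{\psi(\xi/|\xi|)\,|\xi|^2}{R^2+|\xi|^2}\,|F_K(\theta+i\xi)|^2\,d\xi
=\pi(2\pi)^{n-1}\int e^{2\theta\cdot p}\,\psi(\nu_K(p))\,\sigma_K(dp).
\]
\end{lemma}

\begin{proof}
Let $f(p)=e^{\theta\cdot p}\1_K(p)$ and $\Delta(z)=\|f(\cdot+z)-f\|_2^2$. Integration along lines parallel to $z$ gives $\Delta(z)\leq C|z|$ and $R\Delta(z/R)\to\int e^{2\theta\cdot p}|z\cdot\nu_K|\,d\sigma_K$. Write an even $m\in C_c^\infty(\R^n\setminus\{0\})$ as $m(\xi)=\int k(z)\cos(z\cdot\xi)\,dz$, so that $\int k=0$. By Plancherel's theorem and $\pi|s|=\int_\R(1-\cos s\tau)\tau^{-2}d\tau$,
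\begin{align*}
R\int m(\xi/R)|F_K(\theta+i\xi)|^2d\xi&=-\tfrac12(2\pi)^n\int k(z)R\Delta(z/R)\,dz\\
&\to(2\pi)^{n-1}\int e^{2\theta\cdot p}\int_\R m(\tau\nu_K)\,\tau^{-2}\,d\tau\,d\sigma_K .
\end{align*}
The bound on $\Delta$ also gives $\int_{|\xi|\geq\rho}|F_K(\theta+i\xi)|^2d\xi\leq C/\rho$. So the formula extends by approximation to $m(\xi)=\psi(\xi/|\xi|)|\xi|^2/(1+|\xi|^2)$.
\end{proof}

Next let $\Phi$ be a log-concave function on $\R^m$ whose support is a convex body with interior $\Omega$. For $w\in\R^m$ let $\mu_w$ be the probability measure with density proportional to $e^{w\cdot y}\Phi(y)$, and let $\|\theta\|_w$ be the standard deviation of $\theta\cdot y$ under $\mu_w$. The map sending $w$ to the barycenter of $\mu_w$ is a diffeomorphism onto $\Omega$, and its derivative is the covariance matrix. We denote its inverse by $w(y)$. Put
\[
E_y=\{z:\ z\cdot\theta\leq\|\theta\|_{w(y)}\text{ for all }\theta\},
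\]
and let $\cA_\ep Z(y)=\int k_\ep(y,y')Z(y')\,dy'$ be the Lebesgue average of a function $Z$ over the ellipsoid $y+\ep E_y$. In \emph{isotropic coordinates}, where $\mu_w$ has mean zero and identity covariance, its density $\varrho$ satisfies
\begin{equation}\label{eq:iso}
c\,\1_{\{|y|\leq c\}}\leq\varrho(y)\leq Ce^{-c|y|}
\end{equation}
with constants depending only on $m$; see \cite[Section~5]{LV}.

\begin{lemma}\label{lem:local}
There is $c_0>0$ such that the following statements hold for $0<\ep\leq c_0$, $y\in\Omega$ and $w=w(y)$. All constants are independent of $\Phi$ and $y$.
\begin{enumerate}
\item[(a)] If $\ell$ is affine and $\|w'-w\|_w\leq c_0$, then $\int\ell^2d\mu_{w'}\asymp\int\ell^2d\mu_w$. If $\ell\geq0$ on $\Omega$, then $\int\ell^2d\mu_w\leq C(\int\ell\,d\mu_w)^2$.
\item[(b)] A nonnegative concave function on $\Omega$ is constant on $y+\ep E_y$ up to a factor $1+O(\ep)$, and $\int_\Omega k_\ep(y,y')\,dy=1+O(\ep)$ for $y'\in\Omega$. Both expressions $1+O(\ep)$ lie in $[\frac12,2]$.
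\item[(c)] $\cA_{c_0}(Z^2)(y)\leq C\int Z^2d\mu_w$.
\item[(d)] $|\cA_\ep Z(y)|\leq\ep\|Z\|_{L^2(\mu_w)}+C_\ep\sup\{|\int Z\,d\mu_{w'}|:\ \|w'-w\|_w\leq c_0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use isotropic coordinates for $\mu_w$, so that $y=0$ and $E_y$ is the unit ball. For small $c_0$ the densities of the measures $\mu_{w'}$ satisfy \eqref{eq:iso} with other constants. Hence $\int\ell^2d\mu_{w'}\asymp\ell(0)^2+|\nabla\ell|^2$. This and the lower bound in \eqref{eq:iso} give (a), (c) and the first part of (b).

The covariance matrix of $\mu_{w'}$ has bounded derivatives for $w'$ near $w$. By the inverse function theorem, $(1-C\ep)E_y\subset E_{y'}\subset(1+C\ep)E_y$ whenever $y'\in y+\ep E_y$. So $k_\ep(\cdot,y')$ equals $(1+O(\ep))/\lambda_m(\ep E_{y'})$ on a set lying between the two ellipsoids $y'+(1\pm C\ep)\ep E_{y'}$, and vanishes elsewhere. This completes (b).

If (d) fails, there are isotropic log-concave densities $\varrho_j$ and functions $Z_j$ with $\int Z_j^2\varrho_j=1$ and $|\cA_\ep Z_j(0)|\geq\ep$, such that the Laplace transforms of $Z_j\varrho_j$ tend to zero near the origin. By \eqref{eq:iso}, the functions $Z_j\varrho_j$ are bounded in $L^2(e^{c|y|}dy)$. By uniqueness of Laplace transforms they tend weakly to zero. The functions $\log\varrho_j$ are concave and bounded on $\{|y|\leq c\}$, so a subsequence of $1/\varrho_j$ converges uniformly on $\{|y|\leq\ep\}$. Along it $\cA_\ep Z_j(0)\to0$, a contradiction.
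\end{proof}

The last lemma will be used to show that the sections have constant volume.

\begin{lemma}\label{lem:flux}
Let $\varphi$ be a positive log-concave Lipschitz function on a convex body $D$ with $\int\varphi\,\nu_D\,d\sigma_D=0$. Let $\gamma$ be a bounded Borel vector field on $\partial D$ such that $\gamma(x)/\varphi(x)$ is a supergradient of $\log\varphi$ at $x$. Then $\int\gamma\cdot\nu_D\,d\sigma_D\leq0$, and equality implies that $\varphi$ is constant.
\end{lemma}

\begin{proof}
We may assume that $0$ is an interior point of $D$ and that $\varphi\geq e^2$. Choose $\rho_j\uparrow1$ such that $\varphi$ is differentiable at $\rho_jx$ for almost all $x\in\partial D$. For almost all $x\in\partial D$, any two supergradients of $\log\varphi$ at $x$ differ by a multiple of $\nu_D(x)$, by Rademacher's theorem on $\partial D$. By monotonicity, every accumulation point of $\nabla\log\varphi(\rho_jx)$ is a supergradient at $x$ having the largest scalar product with $x$. So $\nabla\varphi(x):=\lim_j\nabla\varphi(\rho_jx)$ exists almost everywhere, and $\nabla\varphi\cdot\nu_D\geq\gamma\cdot\nu_D$.

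If $f$ is smooth and log-concave near $\rho_jD$, then $z\mapsto\int_{\rho_jD}f(x+z)\,dx$ is log-concave near $0$ by Pr\'ekopa's theorem \cite{Pre}. Taking the Laplacian of its logarithm gives
\[
\int_{\partial(\rho_jD)}\nabla f\cdot\nu\leq\Big|\int_{\partial(\rho_jD)}f\nu\Big|^2\Big/\int_{\rho_jD}f .
\]
For $0\leq\ep\leq1$ the function $f=\varphi-\ep\log\varphi$ is log-concave, because $s\mapsto\log(e^s-\ep s)$ is increasing and concave for $s\geq2$. Mollifying $\log f$ shows that the inequality holds for this $f$. Letting $j\to\infty$ we get
\[
\int(1-\ep/\varphi)\,\nabla\varphi\cdot\nu_D\,d\sigma_D\leq C\ep^2 .
\]
The choice $\ep=0$ proves the asserted inequality. If equality holds, then $\int\nabla\varphi\cdot\nu_D\,d\sigma_D=0$, and $\ep\to0$ gives $\int\nabla\log\varphi\cdot\nu_D\,d\sigma_D\geq0$. This integral is the total mass of the nonpositive measure $\Delta\log\varphi$ in the interior of $D$. Hence $\log\varphi$ is affine. Its gradient vanishes because $\int_D\nabla\varphi=0$.
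\end{proof}

\section{The Minkowski decomposition given by a factorization}\label{sec:MN}

From now on $K$ and $H$ are convex bodies with $g_K=g_H$. We write $\Lambda=\log F_K$ on $\R^n$. The measures $\mu_\eta$ and norms $\|\cdot\|_\eta$, $\eta\in\R^n$, refer to $\Phi=\1_K$. For the nonnegative affine function $d_\eta(p)=h_K(\eta)-\eta\cdot p$ on $K$, \eqref{eq:iso} gives
\begin{equation}\label{eq:gap}
\int d_\eta\,d\mu_\eta\leq C .
\end{equation}

\begin{lemma}\label{lem:zeros}
Let $\eta\in\R^n$, $\theta\in S^{n-1}$ and $\ell(s)=\Lambda(\eta+s\theta)$. Let $\cZ$ be the zeros of $\zeta\mapsto F_K(\eta+\zeta\theta)$, counted with multiplicity. At most $C\rho$ of them satisfy $|\zeta|\leq\rho$. Moreover $\sum_{\cZ}|\re(1/\zeta)|\leq C$, and
\begin{equation}\label{eq:carleman}
\sum_{\zeta\in\cZ,\ |\zeta-s|\leq3\rho/4}\frac{(\re\zeta-s)^+}{|\zeta-s|^2}\leq C\big(\ell'(s+\rho)-\ell'(s)\big),\qquad s\in\R,\ \rho>0 .
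\end{equation}
\end{lemma}

\begin{proof}
We have $|F_K(\eta+\zeta\theta)|\leq e^{\ell(\re\zeta)}$, where $\ell$ is convex and $|\ell'|\leq C$. Jensen's formula gives the first claim. The function $f(\zeta)=F_K(\eta+(s+\zeta)\theta)e^{-\ell(s)-\zeta\ell'(s+\rho)}$ has $f(0)=1$ and $|f|\leq1$ on the right half-disc of radius $\rho$. By Carleman's formula \cite{Lev}, its zeros there satisfy $\sum(|\zeta|^{-2}-\rho^{-2})\re\zeta\leq-f'(0)/2$. This gives \eqref{eq:carleman}. The remaining claim follows with $s=0$ and $\rho\to\infty$, applied to $\pm\theta$.
\end{proof}

A \emph{factorization} of $(K,H)$ is a pair $(A,B)$ of entire functions of exponential type, positive on $\R^n$, such that
\[
F_K=AB,\qquad F_H=A^-B .
\]
In that case $(A^-,B)$ is a factorization of $(H,K)$, and $(B,A)$ is one of $(K,-H)$.

\begin{lemma}[cf.\ {\cite[Lemmas 2.2 and 3.1]{LLSY}}]\label{lem:fact}
The pair $(K,H)$ has a factorization.
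\end{lemma}

\begin{proof}
Translations can be absorbed into exponential factors, so let both centroids be at $0$. Write the zero divisors of $F_K$ and $F_H$ as $\mathcal E+\mathcal D$ and $\mathcal E'+\mathcal D$, where $\mathcal E,\mathcal E'$ have no common component. Since $F_KF_K^-=F_HF_H^-$, the divisor $\mathcal E'$ is the reflection of $\mathcal E$. By Lelong's theorem \cite[Chapter~3]{LG}, $\mathcal E$ and $\mathcal D$ are the divisors of entire functions $A$ and $B$ of order at most one. Normalize them by $A(0)=1$, $B(0)=\lambda_n(K)$ and $\nabla A(0)=\nabla B(0)=0$. By Hadamard's theorem, on each complex line through $0$ the four functions are canonical products of genus one, up to their values at $0$. Hence $F_K=AB$ and $F_H=A^-B$. The divisors are invariant under conjugation and miss $\R^n$, so $A,B>0$ on $\R^n$.

For $u\in S^{n-1}$, the zeros of $\zeta\mapsto A(\zeta u)$ come in conjugate pairs, so the sums $\sum_{|\zeta|\leq\rho}1/\zeta$ are bounded by Lemma~\ref{lem:zeros}. With the bound on the number of zeros, the usual estimate for canonical products gives $|A(\zeta u)|\leq e^{C|\zeta|}$ uniformly in $u$. For $z\in\C^n$ and $|s|=1$, the vector $z+s^2\bar z$ is a complex multiple of a real vector. The maximum principle in $s$ gives $|A(z)|\leq e^{2C|z|}$. The same argument applies to $B$.
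\end{proof}

Fix a factorization, and put $\alpha=\log A$ and $\beta=\log B$ on $\R^n$. For a function $Y$ on $K$ let
\[
\|Y\|_*^2=\sup_{\eta\in\R^n}\int|Y|^2\,d\mu_\eta .
\]

\begin{lemma}[cf.\ {\cite[Lemmas 3.1 and 3.2]{LLSY}}]\label{lem:shift}
Let $\eta,\theta\in\R^n$.
\begin{enumerate}
\item[(a)] The functions $P_\theta(z)=A(z-\theta)B(z+\theta)$ and $A(\eta-z)B(\eta+z)$ are the Laplace transforms of real functions $f_\theta\in L^2(K)$ and $f^*_\eta\in L^2(H)$. The Fourier transforms of $e^{\eta\cdot p}f_\theta$ and $e^{\theta\cdot p}f^*_\eta$ have the same modulus.
\item[(b)] $\|f_\theta-1\|_*\leq C|\theta|$ for $|\theta|\leq1$.
\item[(c)] There is a vector field $X$ on $K$ with $\|X\|_*<\infty$ and $\int X\,d\mu_\eta=\nabla\beta(\eta)-\nabla\alpha(\eta)$ for all $\eta$.
\item[(d)] The functions $\alpha,\beta$ are Lipschitz, and $|\nabla\partial_\theta\alpha(\eta)|+|\nabla\partial_\theta\beta(\eta)|\leq C\|\theta\|_\eta$.
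\end{enumerate}
\end{lemma}

\begin{proof}
Since $|A(\bar z)|=|A(z)|$, we have
\[
|P_\theta(\eta+i\xi)|=|A(\eta-\theta-i\xi)B(\eta+\theta+i\xi)|,\qquad\xi\in\R^n .
\]
In particular $|P_\theta(i\xi)|=|F_H(\theta+i\xi)|$ is square integrable. By the Paley--Wiener theorem, $f_\theta$ and likewise $f_\eta^*$ exist and are supported in a ball $\{|p|\leq\rho\}$ independent of $\theta,\eta$. The displayed identity is the claim about moduli. With Plancherel's theorem it gives
\begin{equation}\label{eq:planch}
\int e^{2\eta\cdot p}f_\theta^2\,dp=\int e^{2\theta\cdot p}(f^*_\eta)^2\,dp,\qquad\int(f_\eta^*)^2\,dp=F_K(2\eta).
\end{equation}
So the first integral is at most $e^{2\rho|\theta|}F_K(2\eta)$ for all $\eta$, which forces $\supp f_\theta\subset K$. By symmetry $\supp f^*_\eta\subset H$. This proves (a).

By \eqref{eq:planch}, $\int(f_\theta^2+f_{-\theta}^2)\,d\mu_\eta\leq2\cosh(2\rho|\theta|)$. Also $P_\theta(\eta)P_{-\theta}(\eta)=F_K(\eta+\theta)F_K(\eta-\theta)\geq F_K(\eta)^2$, whence $\int(f_\theta+f_{-\theta})\,d\mu_\eta\geq2$. Thus $\int(f_\theta-1)^2d\mu_\eta\leq2\cosh(2\rho|\theta|)-2$, which is (b).

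For (c), take as $j$th component of $X$ a weak limit point in $L^2(K)$ of $(f_{he_j}-1)/h$ as $h\to0$. Now $\nabla(\beta-\alpha)(\eta)$ and $\nabla(\beta+\alpha)(\eta)$ are the means of $X$ and $p$ under $\mu_\eta$. Their derivatives in direction $\theta$ are the covariances of $X$ and $p$ with $\theta\cdot p$. This gives (d).
\end{proof}

The functions $\alpha_R(z)=R^{-1}\log|A(Rz)|$ and $\beta_R(z)=R^{-1}\log|B(Rz)|$ need not converge as $R\to\infty$. We therefore average over scales. For a sequence $R_j\to\infty$ put
\[
\fm_j\phi=\frac1{\log R_j}\int_1^{R_j}\phi(R)\,\frac{dR}R .
\]
The functions $\fm_j\alpha_R$ and $\fm_j\beta_R$ are plurisubharmonic, at most $C(1+|z|)$, bounded at $0$, and uniformly Lipschitz on $\R^n$. We fix $(R_j)$ such that they converge in $L^1_{\rm loc}(\C^n)$ to plurisubharmonic functions $\bar\alpha,\bar\beta$, and also converge locally uniformly on $\R^n$. For this compactness property, and for Hartogs' lemma used below, see \cite[Theorems 3.2.12 and 3.2.13]{Hor}. For a bounded measurable $\phi$ we let $\Lim\phi$ be the limit of $\fm_j\phi$ along a fixed free ultrafilter. This is a positive linear functional which extends the limit as $R\to\infty$.

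\begin{proposition}\label{prop:MN}
There are compact convex sets $M,N$ such that $\fm_j\alpha_R\to h_M$ and $\fm_j\beta_R\to h_N$ on $\R^n$, and $\bar\alpha(z)\leq h_M(\re z)$ on $\C^n$. They satisfy
\[
K=M+N,\qquad H=-M+N .
\]
\end{proposition}

\begin{proof}
Let $h_1,h_2$ be the limits on $\R^n$. Since $\Lambda(R\eta)/R\to h_K(\eta)$, and similarly for $H$, we have $h_1+h_2=h_K$ and $h_1^-+h_2=h_H$. The means $\fm_j$ are asymptotically dilation invariant, so $\bar\alpha,\bar\beta$ are positively homogeneous. On $\R^n$ we have $\bar\alpha\geq h_1$ and $\bar\beta\geq h_2$, while $\bar\alpha+\bar\beta\leq h_K(\re z)$ everywhere. Hence $\bar\alpha=h_1$ and $\bar\beta=h_2$ on $\R^n$.

Fix $\eta\in\R^n$. By the maximum principle, $(\bar\alpha+\bar\beta)(\zeta\eta)=h_K(\eta)\re\zeta$ for $\re\zeta>0$. So $\bar\alpha(\zeta\eta)$ is harmonic in this half-plane. Being homogeneous and invariant under conjugation, it equals $h_1(\eta)\re\zeta$. The same applies to $-\eta$, and averaging over small discs gives $\bar\alpha(i\eta)=0$.

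For $\xi\in\R^n$, the subharmonic function $\zeta\mapsto\bar\alpha(i\xi+\zeta\eta)$ thus vanishes on the imaginary axis. It has at most linear growth, and $\limsup_{t\to\infty}\bar\alpha(i\xi+t\eta)/t\leq h_1(\eta)$ by homogeneity and upper semicontinuity. The Phragm\'en--Lindel\"of theorem gives $\bar\alpha(\eta+i\xi)\leq h_1(\eta)$. Therefore the continuous function $h_1(\re z)=\sup_\xi\bar\alpha(z+i\xi)$ is plurisubharmonic, which means that $h_1$ is convex. So $h_1$ is a support function, and so is $h_2$.
\end{proof}

\begin{lemma}\label{lem:flat}
Suppose that $M$ lies in a linear subspace $U$, and let $\eta_U$ be the orthogonal projection of $\eta\in\R^n$ onto $U$. Then, for each $\rho>0$,
\[
\Lim\sup_{|\eta|\leq\rho}|\alpha_R(\eta)-\alpha_R(\eta_U)|=0 .
\]
\end{lemma}

\begin{proof}
Fix $\eta\in\R^n$ and $\theta\in U^\perp$, and put $\delta_R=\alpha_R(\eta+\theta)+\alpha_R(\eta-\theta)-2\alpha_R(\eta)$. For $b\geq2$ let $I_R\geq0$ be the mean of $\alpha_R(\eta+\zeta\theta)-\alpha_R(\eta)$ over the circle $|\zeta|=b$. Hartogs' lemma and $\bar\alpha\leq h_M(\re z)$ give $\Lim I_R=0$. The mean of $|\alpha_R(\eta+\zeta\theta)|$ over the circle is $O(b)$, and the Poisson kernels at $\zeta=\pm1$ add up to $2+O(b^{-2})$. So subharmonicity gives $\delta_R\leq2I_R+C/b$, and hence $\Lim\delta_R^+=0$. Also $\Lim\delta_R=0$, since $h_M$ is constant along $\theta$. Thus $\Lim|\delta_R|=0$.

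Apply this at the points $\eta+j\theta$, $|j|\leq m$. It follows that
\[
\Lim\Big|\alpha_R(\eta+\theta)-\alpha_R(\eta)-\frac{\alpha_R(\eta+m\theta)-\alpha_R(\eta-m\theta)}{2m}\Big|=0 .
\]
The numerator differs by at most $C|\eta|$ from $\alpha_R(m\theta)-\alpha_R(-m\theta)$, which tends to $h_K(m\theta)-h_H(m\theta)=0$. Letting $m\to\infty$ gives $\Lim|\alpha_R(\eta+\theta)-\alpha_R(\eta)|=0$. Since the $\alpha_R$ are uniformly Lipschitz, the supremum is handled by a finite net.
\end{proof}

The next lemma compares the odd part of $\alpha$ along a line at two different scales.

\begin{lemma}\label{lem:odd}
With $\eta,\theta,\ell$ as in Lemma~\ref{lem:zeros}, put
\[
O_\eta(t)=\int_1^2\frac{\alpha(\eta+\rho t\theta)-\alpha(\eta-\rho t\theta)}{2\rho t}\,d\rho .
\]
If $0<t\leq T$ and $\kappa\geq2$, then
\[
|O_\eta(T)-O_\eta(t)|\leq C\big(\ell'(3\kappa T)-\ell'(t/\kappa^2)+\ell'(-t/\kappa^2)-\ell'(-3\kappa T)+1/\kappa\big).
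\]
\end{lemma}

\begin{proof}
By Hadamard's theorem, $O_\eta(T)-O_\eta(t)=\sum(\omega(t,\zeta)-\omega(T,\zeta))$. The sum runs over the zeros of $A(\eta+\zeta\theta)$, which form a part of $\cZ$, and
\[
\omega(t,\zeta)=\int_1^2\log\Big|\frac{\zeta+\rho t}{\zeta-\rho t}\Big|\,\frac{d\rho}{2\rho t}
=\int_1^2\operatorname{artanh}\Big(\frac{2\rho t\re\zeta}{|\zeta|^2+\rho^2t^2}\Big)\frac{d\rho}{2\rho t}.
\]
With $x=\re(1/\zeta)$ we have $|\omega|\leq C|x|\min\{1,|\zeta|^2/t^2\}$ and $|\omega-x|\leq C|x|t^2/|\zeta|^2$. By Lemma~\ref{lem:zeros} it follows that
\[
|O_\eta(T)-O_\eta(t)|\leq C\kappa^{-2}+C\sum_{\zeta\in\cZ,\ t/\kappa\leq|\zeta|\leq\kappa T}|\re(1/\zeta)| .
\]
Put $s=t/\kappa^2$. A term with $\re\zeta>0$ is at most $C(\re\zeta-s)^+|\zeta-s|^{-2}+s|\zeta|^{-2}$. We sum the first part by \eqref{eq:carleman} with $\rho=2\kappa T$. The second part sums to at most $C/\kappa$ by the bound on the number of zeros. The terms with $\re\zeta<0$ are treated in the same way with $-\theta$.
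\end{proof}

\section{Opposite faces}\label{sec:faces}

\begin{proposition}\label{prop:faces}
For $S_K$-almost every $u$ we have $-M^u+N^u\subset\conv(H^u\cup H^{-u})$.
\end{proposition}

\begin{proof}
Fix $\theta\in S^{n-1}$ and a continuous even function $h$ on $S^{n-1}$ that majorizes the upper semicontinuous function $u\mapsto\max\{h_{H^u}(\theta),h_{H^{-u}}(\theta)\}$. Since countably many $\theta$ and $h$ suffice, it is enough to prove that
\begin{equation}\label{eq:facegoal}
h_{M^u}(-\theta)+h_{N^u}(\theta)\leq h(u)\qquad\text{for $S_K$-almost every }u .
\end{equation}

\emph{Step 1: a random direction.} Put $J(\eta)=F_K(\eta)e^{-h_K(\eta)}=\int_Ke^{-d_\eta}$. As functions of $t>0$, $J(t\eta)$ decreases and $t^nJ(t\eta)$ increases. For $u\in S^{n-1}$, $R\geq1$ and a small constant $c_1$, consider the ellipsoid
\[
E(u)=\{\eta:\ \|\eta-Ru\|_{Ru}\leq c_1\}.
\]
By \eqref{eq:iso}, $\lambda_n(E(u))\asymp1/J(Ru)$, and $d_{Ru}(p)\geq c|p|-C$ in isotropic coordinates for $\mu_{Ru}$. The set $\{d_{Ru}\leq1\}\subset K$ contains a Euclidean ball of radius $c/R$, so $\|\cdot\|_{Ru}\geq c|\cdot|/R$. If $c_1$ is small, each $\eta\in E(u)$ therefore satisfies
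\[
R/2\leq|\eta|\leq2R,\qquad|d_\eta-d_{Ru}|\leq C+\tfrac12d_{Ru}\ \text{ on }K .
\]
In particular $J(\eta)\asymp J(Ru)$, and $d_\eta\leq C$ on the whole face $K^u$.

Given $p\in\partial K$ with a unique normal $u$, choose $\eta$ uniformly in $E(u)$, put $\omega=\eta/|\eta|$, and write $\bbE$ for the expectation. Since $d_{R\omega}(p)\leq C$, we have $\omega\to u$ as $R\to\infty$, uniformly in the choice of $\eta$. Moving boundary points a fraction at most $1/R$ of the way to a fixed interior point shows that $\sigma_K\{d_\eta\leq C\}\leq CRJ(\eta)$. So if $p$ is distributed according to $\sigma_K$, then $\eta$ has density at most $CRJ(\eta)^2$. Consequently $\omega$ has density at most $CR^{n+1}J(R\omega)^2$ on $S^{n-1}$.

\emph{Step 2: an upper bound.} Let $t>0$. As $\supp f_{t\theta}\subset K$, the function $P_{t\theta}(\zeta\omega)e^{-\zeta h_K(\omega)}$ is bounded for $\re\zeta\geq0$. We estimate the logarithm of its modulus at $\zeta=R$ by the Poisson integral. Using $\int_\R(1+\tau^2)^{-1}\log|\tau|\,d\tau=0$ and Jensen's inequality, we get
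\[
\big(P_{t\theta}(R\omega)e^{-Rh_K(\omega)}\big)^2\leq\int_\R|\tau|^{n+1}|F_H(t\theta+i\tau R\omega)|^2\frac{d\tau}{\pi(1+\tau^2)} .
\]
Multiply by $R^{n+1}e^{-2th(\omega)}$ and integrate over the sphere. With $\xi=\tau R\omega$, the right side becomes $2/\pi$ times the expression in Lemma~\ref{lem:energy} for $H$, $t\theta$ and $\psi=e^{-2th}$. By the choice of $h$, its limit is bounded independently of $t$. Step 1 now gives
\[
\limsup_{R\to\infty}\int\bbE\Big(\frac{P_{t\theta}(R\omega)}{F_K(R\omega)}\,e^{-th(\omega)}\Big)^2\sigma_K(dp)\leq C .
\]
The quantity
\[
\Xi(p,R,t)=\bbE\int_1^2\log\frac{P_{\rho t\theta}(R\omega)}{F_K(R\omega)}\,\frac{d\rho}{\rho t}
\]
is bounded by Lemma~\ref{lem:shift}(d). Since $x^+\leq e^{2x}$, we conclude that
\begin{equation}\label{eq:upper}
\limsup_{R\to\infty}\int\big(\Xi(p,R,t)-h(\nu_K(p))\big)^+\sigma_K(dp)\leq C/t .
\end{equation}

\emph{Step 3: a lower bound.} Fix $p$ with unique normal $u$, and put $\ell(s)=\Lambda(R\omega+s\theta)$. Choose $q\in K^u$ with $\theta\cdot q=h_{K^u}(\theta)$. Restrict the integral defining $F_K(R\omega+s\theta)$ to $q+(K-q)/(1+s)$ and use $d_{R\omega}(q)\leq C$. This gives
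\begin{equation}\label{eq:ell}
\ell'(s)\geq\frac{\ell(s)-\ell(0)}s\geq h_{K^u}(\theta)-\frac{n\log(1+s)+C}s,\qquad s>0 .
\end{equation}
On the other hand, for $\gamma>0$ convexity gives
\[
\limsup_{R\to\infty}\ell'(\gamma R)\leq\frac{h_K(u+2\gamma\theta)-h_K(u+\gamma\theta)}\gamma,
\]
and the right side tends to $h_{K^u}(\theta)$ as $\gamma\to0$. The same estimates hold for $-\theta$. Lemma~\ref{lem:odd} with $T=R/t$ and $\kappa=t^{1/4}$ therefore shows that
\[
\lim_{t\to\infty}\limsup_{R\to\infty}\bbE\,|O_{R\omega}(t)-O_{R\omega}(R/t)|=0 .
\]
Since $\alpha$ is Lipschitz and $\omega\to u$, we may replace $O_{R\omega}(R/t)$ here by $O_{Ru}(R/t)$. By Proposition~\ref{prop:MN},
\[
\lim_{t\to\infty}\lim_{j\to\infty}\fm_j\,2O_{Ru}(R/t)=h_{M^u}(\theta)-h_{M^u}(-\theta).
\]
Now $P_{s\theta}(\eta)=F_K(\eta+s\theta)A(\eta-s\theta)/A(\eta+s\theta)$. Together with \eqref{eq:ell} and $K^u=M^u+N^u$, this yields
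\[
\liminf_{t\to\infty}\liminf_{j\to\infty}\fm_j\,\Xi(p,\cdot,t)\geq h_{N^u}(\theta)+h_{M^u}(-\theta).
\]
Apply $\fm_j$ to the integral in \eqref{eq:upper}. Convexity of $x^+$ and Fatou's lemma, first in $j$ and then in $t$, give \eqref{eq:facegoal}.
\end{proof}

\section{Sections in the boundary}\label{sec:corner}

In this section $\R^n$ is the orthogonal sum of subspaces $L$ and $U$ of dimensions $d,k\geq1$, and $M\subset U$. Points are written as $p=x+t$ with $x\in L$, $t\in U$. By Proposition~\ref{prop:MN}, $K$ and $H$ have the same projection $D$ onto $L$. Their sections are denoted by $K_x=\{t\in U:x+t\in K\}$ and $H_x$. For a unit vector $v\in U$ put
\[
\bar w(v)=\min\{w_K(u):\ u\in v+L\},
\]
and let $\cG(v)$ be the convex set of minimizers. The union $\cG$ of these sets is compact. The element $u(v)$ of least norm in $\cG(v)$ is an odd Borel function of $v$. These objects are the same for $K$ and $H$, and $w_{K_x}\leq\bar w$ for all $x\in D$.

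Throughout the section we assume the following \emph{slab condition}: all sections $K_x,H_x$, $x\in D$, contain $k$-dimensional balls of a common positive radius, and for almost all $x\in D$,
\begin{equation}\label{eq:slab}
w_{K_x}=\bar w\ \text{ on }\supp S_{K_x},\qquad w_{H_x}=\bar w\ \text{ on }\supp S_{H_x}.
\end{equation}
A \emph{corner point} of $K$ is a point $x+t$ with $x\in\partial D$ and $t\in\partial K_x$. The corner points carry the measure $\Sigma_K=\sigma_D(dx)\,\sigma_{K_x}(dt)$, and almost all of them have unique normals $\nu=\nu_D(x)$ and $v=\nu_{K_x}(t)$. The same notation is used for $H$.

\begin{proposition}\label{prop:corner}
If $\omega(\nu,v)$ is a bounded Borel function which is odd in $v$, then
\[
\int\omega(\nu,v)\,w_M(v)\,d\Sigma_K+\int\omega(\nu,v)\,w_M(v)\,d\Sigma_H=0 .
\]
\end{proposition}

To prove this we compare Fourier energies at frequencies with $|\xi_U|\asymp R$ and $|\xi_L|\asymp aR$, where first $R\to\infty$ and then $a\to\infty$. Only the corner points will contribute. We begin with the geometry.

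If \eqref{eq:slab} holds at $x$, then adding the inequalities $h_K(\pm u)\geq\pm u\cdot x+h_{K_x}(\pm v)$ shows that
\begin{equation}\label{eq:support}
h_K(u)=u\cdot x+h_{K_x}(v),\qquad v\in\supp S_{K_x},\ u\in\cG(v).
\end{equation}
Let $\tilde K=\{p:\ u\cdot p\leq h_K(u)\text{ for all }u\in\cG\}$. A convex body is the intersection of its supporting half-spaces with normals in the support of its surface area measure. So $K_x=\tilde K_x$ for almost all $x\in D$, and by convexity $K=\tilde K\cap(D+U)$. Since $\cG$ is bounded and the sections contain balls of fixed radius,
\begin{equation}\label{eq:lip}
\tilde K_{x+z}\,\triangle\,K_x\subset\{t:\ \dist(t,\partial K_x)\leq C|z|\},\qquad x\in D,\ z\in L .
\end{equation}
Thus $K_x$ depends continuously on $x$, and \eqref{eq:slab} and \eqref{eq:support} hold for all $x\in D$.

Call a corner point \emph{regular} if $\nu$ and $v$ are unique and the normal cone of $K$ is two-dimensional. Its linear hull, the \emph{normal plane}, then contains $\nu$ and $\cG(v)$ by \eqref{eq:support}. The points with a normal cone of dimension at least three form an $\cH^{n-2}$-null set \cite[Theorem~2.2.5]{Sch}, and $\Sigma_K\leq C\cH^{n-2}$ by the coarea inequality. So $\Sigma_K$-almost all corner points are regular.

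For $a,R\geq1$ and $p=x+t\in K$ put
\[
r=aR\dist(x,\partial D),\qquad s=R\dist(t,\partial K_x),\qquad W=(1+r)^{-2}(1+s)^{-2},
\]
and let $\vartheta$ be $aR^2$ times Lebesgue measure on $K$. We apply the coarea formula to the two distance functions. It shows that $(r,s)$ has bounded density under $\vartheta$, and that the image of $\vartheta$ under $(p,r,s)$ converges vaguely to $\bar\Sigma=\Sigma_K\otimes dr\,ds$ as $R\to\infty$. Both $r$ and $s$ are concave on $K$, so Lemma~\ref{lem:local}(b),(c) gives
\begin{equation}\label{eq:L2}
\int Y^2W\,d\vartheta\leq C\int\cA_{c_0}(Y^2)\,W\,d\vartheta\leq C\|Y\|_*^2 .
\end{equation}

Let $\LIM$ denote $\Lim$ in the variable $R$, followed by the limit along a fixed free ultrafilter on the integers $a$. By \eqref{eq:L2} and the Riesz representation theorem, each $Y$ with $\|Y\|_*<\infty$ has a \emph{trace} $\bar Y\in L^2(W\bar\Sigma)$, of norm at most $C\|Y\|_*$, such that
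\begin{equation}\label{eq:trace}
\LIM\int Y\,\Gamma(p,r,s)\,d\vartheta=\int\bar Y\,\Gamma\,d\bar\Sigma,\qquad\Gamma\in C_c(K\times(0,\infty)^2).
\end{equation}
We shall also use \eqref{eq:trace} with functions $\Gamma_{a,R}(p)$ on the left and a Borel function $\Gamma$ on the right. This is allowed if $|\Gamma_{a,R}|\leq CW$ and if, for each $a$, we have $\Gamma_{a,R}(p)\to\Gamma(p_*,r_*,s_*)$ whenever $R\to\infty$ and $(p,r,s)\to(p_*,r_*,s_*)$ with $p_*$ regular. Indeed, then $\int(\Gamma_{a,R}-\Gamma')^2W^{-1}d\vartheta\to\int(\Gamma-\Gamma')^2W^{-1}d\bar\Sigma$ for every $\Gamma'\in C_c$. This limit can be made arbitrarily small, and \eqref{eq:L2} controls the error.

\begin{lemma}\label{lem:trace}
\mbox{}
\begin{enumerate}
\item[(a)] As $\theta\to0$, $(\bar f_\theta-1-\theta\cdot\bar X)/|\theta|$ tends weakly to zero in $L^2(W\bar\Sigma)$.
\item[(b)] For $\bar\Sigma$-almost all $(p,r,s)$ we have, with $u=u(v)$,
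\[
\nu\cdot\bar X=h_D(\nu),\qquad u\cdot\bar X=h_N(u)-h_M(u).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Y=(f_\theta-1-\theta\cdot X)/|\theta|$. By Lemma~\ref{lem:shift}, $\|Y\|_*\leq C$. Since $\int f_\theta\,d\mu_\eta=P_\theta(\eta)/F_K(\eta)$ and $\alpha,\beta$ have bounded first and second derivatives, $|\int Y\,d\mu_\eta|\leq C|\theta|$ for all $\eta$. Hence $|\cA_\ep Y|\leq C\ep+C_\ep|\theta|$ by Lemma~\ref{lem:local}(d). Regard $\Gamma\in C_c(K\times(0,\infty)^2)$ as a function on $K$. By Lemma~\ref{lem:local}(b),
\[
\Big|\Gamma(p')-\int\Gamma(p)k_\ep(p,p')\,dp\Big|\leq\delta(\ep)W(p'),
\]
where $\delta(\ep)\to0$ as $\ep\to0$, independently of $a$ and $R$. With \eqref{eq:L2} we get $|\int Y\Gamma\,d\vartheta|\leq C\delta(\ep)+C\ep+C_\ep|\theta|$, and (a) follows.

(b) \emph{Step 1: integration along chords.} Fix a corner point $p_0$ and a unit vector $e\in U$ such that $-e$ points from $p_0$ into the interior of its section. Let $\Omega$ be the interior of the projection of $K$ onto $e^\perp$. For $p\in K$ let $y$ be its projection, and let $\bar y$ be the endpoint in direction $e$ of the chord of $K$ over $y$. By \eqref{eq:lip}, the projection of $p_0$ has a neighborhood $V$ in $\overline\Omega$ over which each chord contains a point at distance at least $c$ from the boundary of its section. On $V$ the map $y\mapsto\bar y$ is continuous, the chords have length at least $c$, and $v\cdot e\geq c$ for all unit normals $v$ of the section at $\bar y$. All corner points near $p_0$ have the form $\bar y$ with $y\in V$.

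For $y\in V$ with $L$-component $x$, choose measurably a normal $\nu(y)$ of $D$ at a boundary point nearest to $x$, and a normal $v(y)\in\supp S_{K_x}$ of the section at $\bar y$. Put $u(y)=u(v(y))$. Let $\bn(y)$ be one of the two fields $\nu$ and $u-(u\cdot\nu)\nu$. Both are bounded. At each $y$ for which $\bar y$ is a regular corner point, both are continuous and they span the normal plane.

Fix $\zeta>0$ and apply the notation of Lemma~\ref{lem:local} in $e^\perp$ to
\[
\Phi(y)=\int_\R e^{\zeta R\tau}\1_K(y+\tau e)\,d\tau,
\]
which is log-concave by Pr\'ekopa's theorem. To avoid confusion we write $\mu'_w$, $w\in e^\perp$, for the resulting measures. Then $\mu'_w$ is the projection of $\mu_\eta$ with $\eta=w+\zeta Re$. Let $Z(y)$ be the mean of $X$ on the chord over $y$ with weight $e^{\zeta R\tau}$. We have
\begin{equation}\label{eq:Z}
\int|Z|^2\,d\mu'_w\leq C,\qquad\int Z\,d\mu'_w=\nabla\Lambda(\eta)-2\nabla\alpha(\eta).
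\end{equation}
We claim that, for $\chi\in C_c(V)$ and $\Gamma_1\in C_c(0,\infty)$,
\begin{equation}\label{eq:claim}
\LIM\,aR\int\chi(y)\Gamma_1(r)\big(\bn\cdot Z-\bn\cdot\bar y+2h_M(\bn)\big)\,dy=0 .
\end{equation}
As $p$ and $\bar y$ tend to a regular corner point, $s/(R|p-\bar y|)\to v\cdot e$. So by the extended form of \eqref{eq:trace}, the left side of \eqref{eq:claim} is
\[
\zeta\int_{\{p=\bar y\}}\chi(y)\Gamma_1(r)e^{-\zeta s/(v\cdot e)}\big(\bn\cdot\bar X-\bn\cdot p+2h_M(\bn)\big)\,d\bar\Sigma .
\]
If this vanishes for all $\chi,\Gamma_1,\zeta$, then $\bn\cdot\bar X=\bn\cdot p-2h_M(\bn)$ almost everywhere near $p_0$, by uniqueness of Laplace transforms. This gives (b), because $h_M$ is constant along $L$, $\nu\cdot p=h_D(\nu)$ and $u\cdot p=h_M(u)+h_N(u)$.

\emph{Step 2: local averaging.} As in \eqref{eq:L2}, the functions $Z$ and $\cA_\ep Z$ are bounded in $L^2(aR\,\1_{\{r\leq r_1\}}dy)$ for each fixed $r_1$, uniformly in $a,R,\ep$. The measures $aR\,\chi\Gamma_1(r)\,dy$ converge weakly as $R\to\infty$, and the limit is concentrated on points $y$ with $\bar y$ regular. So $\bn$ can be approximated by continuous fields, with asymptotically small $L^2$ error. The argument of (a) now shows that replacing $Z$ by $\cA_\ep Z$ changes the left side of \eqref{eq:claim} by an amount that tends to zero with $\ep$.

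\emph{Step 3: evaluation of the averages.} Let $\chi(y)\Gamma_1(r)\neq0$, and regard $\bn=\bn(y)$ as a constant vector. Put $\eta_0=w(y)+\zeta Re$, and consider any $\eta\in\eta_0+e^\perp$ with $\|\eta-\eta_0\|_{\eta_0}\leq c_0$. The barycenter $q$ of $\mu_{\eta_0}$ lies on the chord over $y$, and $\zeta R|q-\bar y|\leq d_{\eta_0}(q)\leq C$ by \eqref{eq:gap}. Hence the affine functions $h_D(\nu(y))-\nu(y)\cdot p$ and $h_K(u(y))-u(y)\cdot p$, which are nonnegative on $K$, are at most $C/R$ at $q$. Here we used \eqref{eq:support}. By Lemma~\ref{lem:local}(a),
\[
\bn\cdot\nabla\Lambda(\eta)=\bn\cdot\bar y+O(1/R),\qquad\|\bn\|_{\eta+\tau R\bn}\leq C/R\quad(0\leq\tau\leq\gamma),
\]
for all sufficiently small $\gamma>0$. Lemma~\ref{lem:shift}(d) therefore gives
\begin{equation}\label{eq:quot}
\bn\cdot\nabla\alpha(\eta)=\gamma^{-1}\big(\alpha_R(\eta/R+\gamma\bn)-\alpha_R(\eta/R)\big)+O(\gamma).
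\end{equation}

Next we locate $\eta$. By \eqref{eq:gap} and Lemma~\ref{lem:local}(a), $d_\eta(\bar y)\leq d_\eta(q)\leq C$. As $r\geq c$, for large $R$ the body $K$ contains a ball of radius $c/(aR)$ about $\bar y-e/R$. This implies $|\eta|\leq CaR$. Moreover $h_{K_x}(\eta_U)-\eta_U\cdot\bar y\leq d_\eta(\bar y)\leq C$ and $\eta_U\cdot e=\zeta R$. So if $R\to\infty$ and $\bar y$ tends to a regular corner point, then $\eta_U/R-\eta_*(y)\to0$ uniformly in $\eta$, where $\eta_*(y)=\zeta v(y)/(v(y)\cdot e)$. Put
\[
Q_R(y)=\gamma^{-1}\big(\alpha_R(\eta_*(y)+\gamma\bn_U)-\alpha_R(\eta_*(y))\big).
\]
We combine \eqref{eq:Z}, \eqref{eq:quot} and Lemma~\ref{lem:flat}, and apply Lemma~\ref{lem:local}(d) to $\bn\cdot Z$ minus the constant $\bn\cdot\bar y-2Q_R(y)$. The result is
\[
|\bn\cdot\cA_\ep Z(y)-\bn\cdot\bar y+2Q_R(y)|\leq C\ep+C_\ep\big(\gamma+\gamma^{-1}(\delta_R+\delta'_R(y))\big).
\]
Here, for fixed $a$, the nonnegative errors $\delta_R,\delta_R'$ are bounded, $\Lim\delta_R=0$, and $\delta'_R(y)\to0$ when $R\to\infty$ and $\bar y$ tends to a regular corner point. Both errors disappear after integration against $aR|\chi\Gamma_1|\,dy$ and application of $\Lim$.

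Finally, $\bn_U$ is $0$ or $v(y)$. So $Q_R$ is a function of $v(y)$, Lipschitz uniformly in $R$, and $\fm_jQ_R\to h_M(\bn)$ uniformly, by Proposition~\ref{prop:MN} and homogeneity. As the measures in Step 2 converge, $Q_R$ may be replaced by $h_M(\bn)$ under the integral and $\Lim$. Letting $\gamma\to0$ and then $\ep\to0$ proves \eqref{eq:claim}.
\end{proof}

We now define the frequency cutoff. Let $0\not\equiv\psi\in C_c^\infty(0,\infty)$ be real, and let $\phi_1,\phi_2$ be smooth real even functions on the unit spheres of $L$ and $U$. Put $m_i(\xi)=\psi(|\xi|)\phi_i(\xi/|\xi|)$. Let $T$ be the self-adjoint operator on $L^2(\R^n)$ with Fourier multiplier
\[
m(\xi)=m_1(\xi_L/(aR))\,m_2(\xi_U/R).
\]
Let $k_0$ be the function on $\R$ with Fourier transform $\psi(|\tau|)^2$, and put $\Gamma_0(r)=\int_{-\infty}^rk_0$. This function decays rapidly, and $\int_0^\infty\Gamma_0=\pi^{-1}\int_0^\infty\psi^2\tau^{-2}d\tau>0$.

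\begin{lemma}\label{lem:T}
Let $\chi\in C_c^\infty(\R^n)$ be real. Then $\limsup_{R\to\infty}aR^2\|T(\chi Y)\|_2^2$ is bounded as $a\to\infty$ for $Y=\1_K$. For every real function $Y$ on $K$ which has this property and satisfies $\|Y\|_*<\infty$,
\[
\LIM\,aR^2\langle T(\chi Y),T(\chi\1_K)\rangle=\int\chi^2\,\bar Y\,\phi_1(\nu)^2\phi_2(v)^2\,\Gamma_0(r)\Gamma_0(s)\,d\bar\Sigma .
\]
\end{lemma}

\begin{proof}
The kernel of $T$ is $k_1(x)k_2(t)$, where $k_1,k_2$ are Schwartz functions of integral zero, dilated to the scales $1/(aR)$ and $1/R$ with fixed $L^1$ norms. Put
\[
\psi_1(x)=(k_1*\1_D)(x),\qquad\psi_2(x,t)=(k_2*\1_{\tilde K_x})(t).
\]
These functions are bounded and decay rapidly in $aR\dist(x,\partial D)$ and $R\dist(t,\partial\tilde K_x)$, respectively. The sections of $\tilde K$ have bounded diameter, so $aR^2\|\psi_1\psi_2\|_2^2\leq C$. We show that, for large $a$ and $R\to\infty$,
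\begin{equation}\label{eq:approx}
\|T(\chi\1_K)-\chi\psi_1\psi_2\|_2\leq C/(aR)+o(1/R).
\end{equation}
This implies the first assertion.

By Taylor's formula, $T(\chi\1_K)-\chi T\1_K=R^{-1}\nabla\chi\cdot T_1\1_K+O(R^{-2})$ in $L^2$, where $T_1$ has a bounded multiplier supported in $\{|\xi|\geq cR\}$. This is $o(1/R)$, so it remains to estimate
\begin{align*}
T\1_K-\psi_1\psi_2={}&\1_D\,T\1_{\tilde K}\\
&+\int k_1(z)\big(\1_D(x-z)-\1_D(x)\big)\big(\psi_2(x-z,t)-\psi_2(x,t)\big)\,dz .
\end{align*}
Where the integrand is nonzero, \eqref{eq:lip} shows that its last factor is at most $CR|z|$ and has $L^1(U)$ norm at most $C|z|$. Since $\lambda_d(D\triangle(D+z))\leq C|z|$, the integral has $L^2$ norm at most $CR^{1/2}(aR)^{-3/2}\leq C/(aR)$.

Now consider $T\1_{\tilde K}$. Almost every normal $\bn$ of $\tilde K$ is a multiple of an element of $\cG$, so $|\bn_L|\leq C|\bn_U|$. For such a unit vector $\bn$, the vector $b(\xi)=\xi_L-(\xi_L\cdot\bn_L)\bn_U/|\bn_U|^2$ is orthogonal to $\bn$. For large $a$ it satisfies $b\cdot\xi\geq|\xi_L|^2/2$ on $\supp m$. Thus $T\1_{\tilde K}=\kappa_\bn*\nabla\1_{\tilde K}$, where the vector kernel $\kappa_\bn$ has Fourier transform $mb/(ib\cdot\xi)$. It satisfies $\kappa_\bn\cdot\bn=0$ and, by scaling,
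\[
|\kappa_\bn|\leq\frac{C\varrho}{aR},\qquad\varrho(x+t)=(aR)^dR^k(1+aR|x|+R|t|)^{-l},
\]
with $l$ as large as we wish. Write $\tilde\nu,\tilde\sigma$ for the normal and surface measure of $\tilde K$. Then
\[
|T\1_{\tilde K}(p)|\leq\frac C{aR}\int\varrho(p-q)\,|\tilde\nu(q)-\bn|\,\tilde\sigma(dq).
\]
Take $\bn=\tilde\nu(q')$, apply the Cauchy--Schwarz inequality, and average over $q'$ with weight $\varrho(p-q')\tilde\sigma(dq')$. This gives
\[
(aR)^2|T\1_{\tilde K}(p)|^2\leq C\iint\varrho(p-q)\varrho(p-q')\,|\tilde\nu(q)-\tilde\nu(q')|^2\,\tilde\sigma(dq)\,\tilde\sigma(dq').
\]
Integrate over $p\in D+U$. Up to an error $o(1)$, only pairs $q,q'$ lying in one of finitely many small neighborhoods of points of $K\cap\partial\tilde K$ contribute. In each of them, $\partial\tilde K$ is the graph of a concave Lipschitz function $G$ over a hyperplane $e^\perp$ with $e\in U$. If $y,y'$ are the projections of $q,q'$, then $(\varrho*\varrho)(q-q')\leq CR\varrho'(y-y')$ for a function $\varrho'$ on $e^\perp$ with $\int|z|\varrho'(z)\,dz\leq C/R$. As $\nabla G$ is bounded and of bounded variation, $\int|\nabla G(y+z)-\nabla G(y)|^2dy\leq C|z|$. So the integral over $p$ is bounded by a constant, and \eqref{eq:approx} is proved.

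By \eqref{eq:approx} and the assumption on $Y$, the limit in the lemma equals $\LIM\int\chi Y\,T(\chi\psi_1\psi_2)\,d\vartheta$. Define $\Psi_1,\Psi_2$ like $\psi_1,\psi_2$, with the kernels $k_i*k_i$ in place of $k_i$. On $K$, the decay of $\psi_1,\psi_2$ and \eqref{eq:lip} give
\begin{gather*}
T(\chi\psi_1\psi_2)=\chi\int k_1(z)\psi_1(x-z)\Psi_2(x-z,t)\,dz+O(W/R),\\
|\Psi_2(x-z,t)-\Psi_2(x,t)|\leq CR|z|(1+R|z|)^2(1+s)^{-2}.
\end{gather*}
Hence $T(\chi\psi_1\psi_2)=\chi\Psi_1\Psi_2+O(W/a+W/R)$, and by \eqref{eq:L2} the error does not affect the limit. Finally, $|\Psi_1\Psi_2|\leq CW$. If $R\to\infty$ and $(p,r,s)\to(p_*,r_*,s_*)$ with $p_*$ regular, then $aR(D-x)$ and $R(K_x-t)$ converge to half-spaces with normals $\nu$ and $v$. So $\Psi_1\to\phi_1(\nu)^2\Gamma_0(r_*)$ and $\Psi_2\to\phi_2(v)^2\Gamma_0(s_*)$. The extended form of \eqref{eq:trace} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:corner}]
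Normalize $\psi$ by $\int_0^\infty\Gamma_0=1$, and put
\[
\phi=\phi_1(\nu)^2\phi_2(v)^2,\qquad X_K(p)=\iint\bar X(p,r,s)\Gamma_0(r)\Gamma_0(s)\,dr\,ds .
\]
Everything above applies also to the factorization $(A^-,B)$ of $(H,K)$, with $f^*_\eta$ and $-M$ in place of $f_\theta$ and $M$. This gives a field $X_H$ on the corner points of $H$.

Let $T'$ be an operator of the same kind as $T$, with $\phi_1=\phi_2=1$ and with radial factor equal to $1$ near $\supp\psi$. For $\chi\in C_c^\infty(\R^n)$, the rapid decay of its Fourier transform and Lemma~\ref{lem:shift}(a) give
\[
\|T(\chi f_\theta)\|_2\leq C\|T'f_\theta\|_2+O(R^{-2})=C\|T'(e^{\theta\cdot p}\1_H)\|_2+O(R^{-2}).
\]
By Lemma~\ref{lem:T} for $H$, $\limsup_RaR^2\|T(\chi f_\theta)\|_2^2$ is therefore bounded for large $a$. The estimates are uniform for $|\theta|\leq1$ and for $\chi$ in bounded subsets of $C_c^\infty$. For $|\eta|,|\theta|\leq1$ we can thus define, again by Lemma~\ref{lem:shift}(a),
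\[
E(\eta,\theta)=\LIM\,aR^2\|T(e^{\eta\cdot p}f_\theta)\|_2^2=\LIM\,aR^2\|T(e^{\theta\cdot p}f^*_\eta)\|_2^2 .
\]
The same estimates bound the derivatives of order at most three of the first expression in $\eta$, and of the second in $\theta$, before the limit is taken. So $E$ has a second order Taylor expansion in each of its two arguments, with a cubic remainder that is uniform in the other argument.

We use the inequality $\|f\|^2\geq2\langle f,g\rangle-\|g\|^2$ with $g=T(e^{\eta\cdot p}\1_K)$. Lemmas~\ref{lem:T} and~\ref{lem:trace}(a) give
\[
E(\eta,\theta)\geq\int\phi\,e^{2\eta\cdot p}(1+2\theta\cdot X_K)\,d\Sigma_K-o(|\theta|),
\]
with equality at $\theta=0$. Hence
\[
E(\eta,0)=\int\phi\,e^{2\eta\cdot p}\,d\Sigma_K,\qquad\nabla_\theta E(\eta,0)=2\int\phi\,e^{2\eta\cdot p}X_K\,d\Sigma_K .
\]
In the same way $E(0,\theta)$ and $\nabla_\eta E(0,\theta)$ are expressed by $\Sigma_H$ and $X_H$. The two mixed derivatives of $E$ at the origin agree. Indeed, by the Taylor expansions both are the limit as $h\to0$ of $(4h^2)^{-1}\sum\ep_1\ep_2E(\ep_1he_i,\ep_2he_j)$, summed over $\ep_1,\ep_2=\pm1$. Comparing the values, first derivatives and mixed derivatives at the origin, we obtain
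\begin{equation}\label{eq:bilinear}
\int\phi\;\ell_1(p)\,\ell_2(X_K)\,d\Sigma_K=\int\phi\;\ell_1(X_H)\,\ell_2(p)\,d\Sigma_H
\end{equation}
for all affine functions $\ell_1,\ell_2$. By polarization and approximation, $\phi$ may be any bounded Borel function of $(\nu,v)$ that is even in each variable. We may then also let $\phi,\ell_1,\ell_2$ all depend on $(\nu,v)$, provided that the coefficients of $\phi\,\ell_1\otimes\ell_2$ are bounded, Borel, and even in each variable.

It suffices to treat functions $\omega$ that are even or odd in $\nu$. Take $\phi=\omega$ and
\[
\ell_2(p)=2u\cdot p-h_H(u)+h_H(-u),\qquad u=u(v),
\]
which is odd in $v$. Take $\ell_1=1$ if $\omega$ is even in $\nu$, and $\ell_1(p)=(2\nu\cdot p-h_D(\nu)+h_D(-\nu))/w_D(\nu)$ if it is odd. By Lemma~\ref{lem:trace}(b), the factor $\ell_1$ equals $1$ on both sides of \eqref{eq:bilinear}, and $\ell_2(X_K)=w_N(u)-w_M(u)$. At the corner points of $H$ we have $\ell_2(p)=w_N(u)+w_M(u)$ by \eqref{eq:support}. Thus
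\[
\int\omega\,(w_N-w_M)(u)\,d\Sigma_K=\int\omega\,(w_N+w_M)(u)\,d\Sigma_H .
\]
The same equation holds with $K$ and $H$ interchanged. Adding the two equations and using $w_M(u)=w_M(v)$ proves the proposition.
\end{proof}

\section{Direct summands}\label{sec:proof}

We now drop the assumptions of Section~\ref{sec:corner}. Consider the linear subspaces
\[
L=\{u:\ w_M(u)=0\},\qquad L'=\{u:\ w_N(u)=0\}.
\]
Since $M+N$ has interior points, $L\cap L'=\{0\}$.

\begin{corollary}\label{cor:S}
We have $S_K=S_{-H}$ on $S^{n-1}\setminus L$, and $S_K=S_H$ on $S^{n-1}\setminus L'$.
\end{corollary}

\begin{proof}
The prisms $K\times[0,1]$ and $H\times[0,1]$ in $\R^{n+1}$ have the factorization $A(z)$, $B(z)(e^{z_{n+1}}-1)/z_{n+1}$, with the same set $M$. They satisfy the slab condition with $U=\R^n$. By Proposition~\ref{prop:corner}, the measure $w_M\,(S_K+S_H)$ is even. Hence $S_K+S_H=S_{-K}+S_{-H}$ outside $L$. Moreover $S_K+S_{-K}=S_H+S_{-H}$, by \eqref{eq:matheron} and the injectivity of the cosine transform on even measures. Adding these equations gives the first claim. The second follows by using the factorization $(B,A)$ of $(K,-H)$.
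\end{proof}

\begin{proposition}\label{prop:split}
If $H$ is a translate of neither $K$ nor $-K$, then $K$ is not directly indecomposable.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:S} and Minkowski's uniqueness theorem \cite[Theorem~8.1.1]{Sch}, both $L$ and $L'$ are nonzero. Hence $U=L^\perp$ has dimension $k$ with $0<k<n$. Replacing $(A,B)$ by $(e^{-q\cdot z}A,e^{q\cdot z}B)$ with $q\in M$ only translates $M$, $N$ and $H$. So we may assume that $M$ is a convex body in $U$. We use the notation of Section~\ref{sec:corner} and write $\pi$ for the projection onto $L$. Every section $K_x$ or $H_x$, $x\in D$, contains a translate of $M$ or $-M$.

We first show that
\begin{equation}\label{eq:proj}
\pi K^u=\pi K^{-u}\qquad\text{for $S_K$-almost all }u\notin L,
\end{equation}
and likewise for $H$. If $u\in L'$, both faces contain a translate of $N$, so both projections equal $D$. Outside $L\cup L'$, the measures $S_K$ and $S_H$ are equal and even by Corollary~\ref{cor:S}. For almost all such $u$, Proposition~\ref{prop:faces} therefore applies at both $u$ and $-u$, to both $(K,H)$ and $(H,K)$. Fix such a $u$ and a vector $e\in L$, and put
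\[
a_\pm=h_{K^{\pm u}}(e),\qquad b_\pm=h_{H^{\pm u}}(e),\qquad\lambda=w_M(u)/w_K(u)\in(0,1).
\]
Evaluating the support functions in Proposition~\ref{prop:faces} at $e+\tau u$ gives
\[
a_+\leq\max\{b_++\tau w_M(u),\ b_--\tau w_N(u)\},\qquad\tau\in\R .
\]
Choose $\tau$ so that the two terms are equal. This gives the first of the four inequalities
\[
a_\pm\leq(1-\lambda)b_\pm+\lambda b_\mp,\qquad b_\pm\leq(1-\lambda)a_\pm+\lambda a_\mp,
\]
and the others follow by symmetry. Considering the largest of the four numbers, we see that they are all equal. This proves \eqref{eq:proj} for $K$ and $H$.

Let $x$ be an interior point of $D$, and suppose that $x+t\in\partial K$ has a normal $u$ satisfying \eqref{eq:proj}. Then $x+K_x$ meets both $K^u$ and $K^{-u}$, so $w_{K_x}(u_U)=w_K(u)$. Hence $w_{K_x}(v)=\bar w(v)$ for the normal $v=u_U/|u_U|$ of $K_x$ at $t$. By the coarea inequality this applies, for almost all $x$, to $\sigma_{K_x}$-almost all $t$. Since $w_{K_x}$ and $\bar w$ are continuous, they agree on $\supp S_{K_x}$. The same holds for $H$, so the slab condition is satisfied.

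Put $\varphi_K(x)=\lambda_k(K_x)$. This function is positive and log-concave on $D$, and it is Lipschitz by \eqref{eq:lip}. Put also
\[
\gamma_K(x)=-\int\pi u(v)\,S_{K_x}(dv).
\]
For $x,x'\in D$ and $v\in\supp S_{K_x}$, \eqref{eq:support} gives $h_{K_{x'}}(v)\leq h_{K_x}(v)-u(v)\cdot(x'-x)$. We integrate with respect to $S_{K_x}$ and use Minkowski's first inequality \cite[Theorem~7.2.1]{Sch} to get
\[
k\,\varphi_K(x)^{1-1/k}\varphi_K(x')^{1/k}\leq k\,\varphi_K(x)+\gamma_K(x)\cdot(x'-x).
\]
So $\gamma_K(x)/\varphi_K(x)$ is a supergradient of $\log\varphi_K$ at $x$.

The measure $S_K$ has centroid $0$ and is even outside $L\cup L'$. Since $L\cap L'=\{0\}$, it follows that
\[
\int\varphi_K\,\nu_D\,d\sigma_D=\int_{S^{n-1}\cap L}u\,S_K(du)=0 .
\]
The same statements hold for $H$. By Lemma~\ref{lem:flux}, both $\int\gamma_K\cdot\nu_D\,d\sigma_D$ and $\int\gamma_H\cdot\nu_D\,d\sigma_D$ are nonpositive. Their sum is zero, by Proposition~\ref{prop:corner} with $\omega(\nu,v)=-u(v)\cdot\nu/w_M(v)$. Thus both vanish, and Lemma~\ref{lem:flux} shows that $\varphi_K$ is constant.

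By the equality case of the Brunn--Minkowski inequality, $K_x=K_0+\ell(x)$ for a convex body $K_0$ in $U$ and a map $\ell:D\to U$. Convexity of $K$ forces $\ell$ to be affine. Hence $K$ is, up to a translation, the direct sum of $K_0$ and $\{x+\ell(x):x\in D\}$. These sets have the positive dimensions $k$ and $n-k$.
\end{proof}

The remaining reduction to the summands is elementary; compare \cite{B09}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Equality of covariograms is preserved by invertible linear maps, so direct sums may be treated as Cartesian products. The condition is sufficient because $g_{K_1\times K_2}(y_1,y_2)=g_{K_1}(y_1)g_{K_2}(y_2)$ and $g_{-K_1}=g_{K_1}$.

For necessity we use induction on $n$. If $H$ is a translate of $K$ or $-K$, as is always the case for $n=1$, there is nothing to prove. Otherwise Proposition~\ref{prop:split} allows us to assume that $K=K'\times K''$ with factors of smaller dimension. For $u',u''$ in the two coordinate subspaces,
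\[
w_H(u'+u'')=w_K(u'+u'')=w_H(u')+w_H(u'').
\]
As $h_H$ and $h_{-H}$ are subadditive, this forces $h_H(u'+u'')=h_H(u')+h_H(u'')$. So $H=H'\times H''$ with the same subspaces. It follows that $g_{K'}=c\,g_{H'}$ and $g_{K''}=c^{-1}g_{H''}$ for some $c>0$. Every covariogram satisfies $\int g=g(0)^2$, so $c=1$. Apply the induction hypothesis to $(K',H')$ and $(K'',H'')$, and collect the reflected summands in $K_1$ and the others in $K_2$.
\end{proof}

\section{An application: Contact distributions of Boolean models}\label{sec:appl}

The stationary Boolean model with intensity $\gamma>0$ and grain $K$ is the union $Z$ of the translates of $K$ by the points of a stationary Poisson process of intensity $\gamma$. For compact $Q$ it satisfies $\Pr(Z\cap Q=\emptyset)=\exp(-\gamma\lambda_n(Q-K))$; see \cite{SW}.

\begin{proof}[Proof of Theorem~\ref{thm:boolean}]
For $Q=\{0,y\}$ we obtain
\[
-\log\big(1-H_Q(r)\big)=\gamma\big(g_K(0)-g_K(ry)\big).
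\]
Since $g_K$ has compact support, knowing these functions for all $y$ is the same as knowing $\gamma g_K$. This function has the value $\gamma\lambda_n(K)$ at the origin and the integral $\gamma\lambda_n(K)^2$. So it determines $\gamma$ and $g_K$ separately, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
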